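\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\cals}{\mathcal{S}}
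\newcommand{\calu}{\mathcal{U}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\fro}{\mathfrak{o}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbW}{\mathbb{W}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\vir}{\mathrm{vir}}

\title[The Weil Character over a Finite Ring]
{Howe Duality and the Decomposition of the Weil Character over a Finite Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Howe correspondence, Weil representation, finite ring, Clifford--Weil group}
\subjclass[2020]{Primary: 20C33; Secondary: 11F27, 22E50, 94B05}

\begin{document}

\begin{abstract}
We prove Howe duality for the Weil representations attached to an arbitrary finite form ring.
For the symplectic group over a finite commutative local ring of odd residue characteristic,
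we compute the theta lift of every irreducible character to every orthogonal group,
by reduction to the rule of Aubert--Michel--Rouquier and Pan over the residue field.
The first step proves the weight enumerator conjecture of Nebe, Rains and Sloane.
As an application we find all $K$-types of $p$-adic theta lifts in the stable range.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $(G,G')$ be a dual pair of a symplectic group and an orthogonal group
over a finite field of odd characteristic.
The Weil character of $G\times G'$ can be written as
\[
\omega=\sum_{\pi\in\cale(G)}\pi\otimes\Theta(\pi),
\]
where $\cale(G)$ is the set of irreducible characters of $G$,
and the problem of the \emph{Howe correspondence} is to find the characters $\Theta(\pi)$ of $G'$.
Srinivasan \cite{Sr} found the uniform projection of $\omega$,
and Aubert, Michel and Rouquier \cite{AMR} conjectured a formula for its unipotent part.
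Pan showed in \cite{P1} that their formula has the correct uniform projection,
and went on to solve the whole problem in \cite{P2}, \cite{P3}.
Ma, Qiu and Zou \cite{MQZ} gave a second solution. A survey is \cite{Au}.

\subsection{}
The Weil representation also exists over finite rings such as $\bbZ/p^m$.
In this form it governs theta series, self-dual codes,
and the restriction of $p$-adic theta lifts to compact open subgroups.
Kloosterman \cite{Kl} and Nobs--Wolfart \cite{NW} used it to construct the characters of $\SL_2(\bbZ/p^m)$.
In higher rank, the case of a quadratic form in one variable is studied in \cite{CMS}.
As far as we know, no general description of the Howe correspondence is available, even over $\bbZ/p^2$.

There are two obstacles.
The solutions over a field rest on Lusztig's classification or on Harish-Chandra theory,
and no classification of $\cale(\Sp_{2n}(\bbZ/p^m))$ is known.
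Moreover, quadratic modules which are not free have to be allowed.
A Witt class is then only partially ordered, so it is not clear that a character has a first occurrence.

\subsection{}
Let $R$ be a finite commutative local ring whose residue field $k$ has odd order $q$.
A \emph{quadratic $R$-module} is a finite $R$-module $W$ with a nonsingular symmetric pairing
$\beta\colon W\times W\to\bbQ/\bbZ$ such that $\beta(rv,w)=\beta(v,rw)$.
Those which are vector spaces over $k$ are called \emph{spaces}.
The \emph{reductions} of $W$ are the modules $W_D=D^\perp/D$ with $D$ an isotropic submodule.
Reduction generates Witt equivalence, and each of the four Witt classes contains one Witt tower of spaces.

The group $\Sp_{2n}(R)\times\rmO(W)$ acts on $\omega_{n,W}=\bbC[W^n]$, and we put
$\Theta_W(\pi)=\Hom_{\Sp_{2n}(R)}(\pi,\omega_{n,W})$.
For $\sigma\in\cale(\rmO(W'))$ we define the induced character
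\begin{equation}\label{Delta}
\Delta_W(\sigma)=\sum_{D}\Ind_{\rmO(W)_D}^{\rmO(W)}\sigma ,
\end{equation}
where $D$ runs over the $\rmO(W)$-orbits of isotropic submodules with $W_D\simeq W'$,
and the stabilizer $\rmO(W)_D$ acts through $\rmO(W_D)$.
Pairs $(W',\sigma)$ are always taken up to isometry.

The simplest case of our problem is to find the invariant vectors.
Nebe, Rains and Sloane posed it for all finite \emph{form rings},
a setting which allows noncommutative rings, hermitian forms and characteristic two.
There the Weil operators generate the \emph{Clifford--Weil group}.
Their weight enumerator conjecture (\cite{NRS} \S 5.5) reads as follows.

\begin{conj*}
The vectors fixed by the Clifford--Weil group of a finite representation of a finite form ring
are spanned by the characteristic functions of the self-dual isotropic submodules.
\end{conj*}

They proved it for triangular form rings and for products of matrix rings over chain rings.
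The latter class includes the matrix rings over $\bbZ/N$.

\subsection{}
We prove the following three theorems (Theorems~\ref{invariants}, \ref{duality} and \ref{main}).

\begin{thmA}
The weight enumerator conjecture is true.
\end{thmA}

From this we deduce Howe duality for every finite form ring.
For symplectic groups it takes the following form.

\begin{thmB}
Fix a Witt class $\calw$, and let $\pi\in\cale(\Sp_{2n}(R))$.
There is a unique module $W(\pi)\in\calw$ such that, for $W\in\calw$,
we have $\Theta_W(\pi)\neq0$ if and only if $W(\pi)$ is a reduction of $W$.
The character $\Theta_{W(\pi)}(\pi)$ is irreducible, and together with $W(\pi)$ it determines $\pi$.
\end{thmB}

To describe all the lifts, we single out in Section~\ref{chains} the \emph{pure} characters $\tau\in\cale(\rmO(T))$,
and attach to each of them an integer $c(\tau)\geq0$.
Every irreducible character of $\rmO(W)$ has a unique factorization $\tau*\rho$,
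where $W=T\perp U$, the character $\tau$ is pure, $U$ is a space, and $\rho\in\cale(\rmO(U))$.
On the other hand, once a Witt tower is fixed,
a character $\bar\pi\in\cale(\Sp_{2m}(k))$ is labelled within its series by two partitions.
Deleting the $i$-th $\beta$-number of one of them gives the label of a character $\rho^{(i)}(\bar\pi)$
of an orthogonal group over $k$; see (\ref{rhoi}).

\begin{thmC}
Fix a Witt class $\calw$.
There is an explicit bijection $(\tau,\bar\pi)\mapsto\Psi_\tau(\bar\pi)$ onto $\cale(\Sp_{2n}(R))$
from the set of pairs of a pure character $\tau$ with $c=c(\tau)\leq n$ and a character $\bar\pi\in\cale(\Sp_{2n-2c}(k))$.
For every $W\in\calw$,
\[
\Theta_W\bigl(\Psi_\tau(\bar\pi)\bigr)=\sum_{i\geq1}(-1)^{i-1}\Delta_W\bigl(\tau*\rho^{(i)}(\bar\pi)\bigr).
\]
\end{thmC}

No condition is imposed on $n$, on $W$ or on the size of $q$, and $R$ need not be a principal ideal ring.
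We also obtain a product formula for the degree of $\Psi_\tau(\bar\pi)$.
Thus the pure part of a character passes through the correspondence unchanged,
much as the eigenvalues other than $\pm1$ of a Lusztig parameter do in \cite{P3}.
We do not classify the pure characters.
By Theorem~C, this would amount to classifying the characters of all the groups $\Sp_{2n}(R)$.

Passing to the limit, we determine the restriction to $\Sp_{2n}(\fro)$
of every big theta lift in the stable range over a non-archimedean local field
of odd residue characteristic with ring of integers $\fro$ (Theorem~\ref{padic}).

\subsection{}
The case $R=k$ of Theorem~C is a form of the theorem of Pan and Ma--Qiu--Zou, which we use and do not reprove.
Over a field, the map $\eta$ below is due to Gurevich and Howe \cite{GH} in the stable range,
and the role of isotropic subspaces and Lagrangian relations is known from \cite{GNW}, \cite{MG} and \cite{Kr}.
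The passage from Theorem~A to Theorem~B is formal.
It is parallel to Knop's treatment of general linear groups over rings by linear relations \cite{Kn},
and for chain rings it needs only the result of \cite{NRS}.
For $\SL_2(\bbZ)$, M\"uller \cite{Mu} determined when the whole Weil representation comes from proper reductions.
Our chains are modelled on the derivatives of Bernstein and Zelevinsky \cite{BZ}.

\subsection{}
Section~\ref{modules} introduces quadratic modules and their Weil representations.
In Section~\ref{statement} we recall the correspondence over a field and state the main results.
Theorems~A and B are proved in Section~\ref{invsec}.
The factorization $\tau*\rho$ is constructed in Section~\ref{chains}.
Section~\ref{puresec} treats pure characters, and Section~\ref{generalsec} completes the proof of Theorem~C.
Section~\ref{padicsec} contains the $p$-adic application.


\section{Quadratic Modules and Weil Representations}\label{modules}

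\subsection{Quadratic modules}
Fix a finite ring $A$, an anti-automorphism $J$ of $A$ whose square is inner, and a unit $\varepsilon$.
Fix also a set $\Phi$ with maps $\lambda\colon\Phi\to A$,
$(\phi,r)\mapsto\phi[r]$ from $\Phi\times A$ to $\Phi$, and $r\mapsto\{r\}$ from $A$ to $\Phi$.
A \emph{quadratic module} is a finite left $A$-module $M$ with a nonsingular biadditive map
$\beta\colon M\times M\to\bbQ/\bbZ$ and maps $Q_\phi\colon M\to\bbQ/\bbZ$, for $\phi\in\Phi$, such that
\begin{gather*}
\beta(rv,w)=\beta(v,r^Jw),\qquad\beta(v,w)=\beta(w,\varepsilon v),\qquad\beta(v,rv)=Q_{\{r\}}(v),\\
Q_\phi(v+w)=Q_\phi(v)+Q_\phi(w)+\beta(v,\lambda(\phi)w),\qquad Q_\phi(rv)=Q_{\phi[r]}(v).
\end{gather*}
Every finite representation of a finite form ring in the sense of \cite{NRS} is of this kind.
The remaining axioms of a form ring will not be needed.
We write $M\perp N$ for the orthogonal sum, $-M$ for $M$ with all forms negated, and $\rmO(M)$ for the isometry group.

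A vector $v$ is \emph{isotropic} if $Q_\phi(v)=0$ for all $\phi$.
A submodule $D$ is \emph{isotropic} if $\beta$ and all $Q_\phi$ vanish on it,
and \emph{Lagrangian} if moreover $D=D^\perp$.
The axioms show that an isotropic vector generates an isotropic submodule.
If $D$ is isotropic, then $M_D=D^\perp/D$ is a quadratic module, called a \emph{reduction} of $M$.

\subsection{The Weil representation}
An idempotent $\iota\in A$ is \emph{symmetric} if $\iota A\simeq\iota^JA$.
This means that there are $a\in\iota^JA\iota$ and $a'\in\iota A\iota^J$ with $a'a=\iota$ and $aa'=\iota^J$.
Then $(w,v)\mapsto\beta(w,av)$ is a perfect pairing on $\iota M$.
Let $\calg$ be the free group on the units $u$ of $A$, the elements $\phi\in\Phi$, and the pairs $(\iota,a)$ as above.
Put $\bfe(t)=\exp(2\pi\sqrt{-1}\,t)$.
The group $\calg$ acts on the space $\omega_M=\bbC[M]$, with orthonormal basis $(\delta_v)$, by
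\begin{gather*}
u\cdot\delta_v=\delta_{uv},\qquad\phi\cdot\delta_v=\bfe(Q_\phi(v))\delta_v,\\
(\iota,a)\cdot\delta_v=|\iota M|^{-1/2}\sum_{w\in\iota M}\bfe(\beta(w,av))\,\delta_{w+(1-\iota)v}.
\end{gather*}
Its image is the Clifford--Weil group.
The action is unitary and commutes with the permutation action of $\rmO(M)$.
Moreover $\omega_{M\perp N}=\omega_M\otimes\omega_N$, and $\omega_{-M}$ is the complex conjugate of $\omega_M$.

\begin{lemma}[\cite{NRS}]\label{easy}
The characteristic function $1_L$ of a Lagrangian $L$ is fixed by $\calg$.
\end{lemma}
\begin{proof}
This is clear for $u$ and $\phi$.
We have $L=\iota L\oplus(1-\iota)L$ and $a\iota L=\iota^JL$.
So the annihilator of $\iota L$ for the pairing on $\iota M$ is $\iota M\cap L^\perp=\iota L$,
and the Fourier transform on $\iota M$ fixes $1_{\iota L}$.
\end{proof}

\subsection{Lagrangian relations}
Since $\omega_{N\perp-M}=\Hom(\omega_M,\omega_N)$, a Lagrangian $L\subset N\perp-M$ gives a $\calg$-map
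\[
T_L\colon\omega_M\to\omega_N,\qquad\delta_v\mapsto\sum_{(w,v)\in L}\delta_w .
\]
In particular an isotropic submodule $D\subset M$ gives an injective $\calg$-map
$j_D\colon\omega_{M_D}\to\omega_M$, which sends $\delta_{v+D}$ to $1_{v+D}$.
Let $\omega^D$ be its image.

For a general Lagrangian $L$, put $D=L\cap M$ and $D'=L\cap N$.
Because $L=L^\perp$, the projections of $L$ are $D^\perp$ and $D'^\perp$.
So $L$ induces an isometry $\theta\colon M_D\to N_{D'}$, and
\begin{equation}\label{goursat}
T_L=j_{D'}\circ\theta\circ j_D^*.
\end{equation}

The \emph{new part} $\omega_M^\new$ is the orthogonal complement of $\sum_{D\neq0}\omega^D$.
Since $j_D\circ j_{D'/D}=j_{D'}$, induction on $|M|$ gives
\begin{equation}\label{span}
\omega_M=\sum_Dj_D\bigl(\omega^\new_{M_D}\bigr).
\end{equation}
For $\sigma\in\cale(\rmO(M))$ we put $\eta(\sigma)=\Hom_{\rmO(M)}(\sigma,\omega_M^\new)$.


\section{Howe Correspondence over a Finite Ring}\label{statement}

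\subsection{Symplectic groups over a local ring}\label{symplectic}
Let $R$, $k$, $q$ be as in the introduction, and let $\frm$ be the maximal ideal of $R$.
Take $A=M_n(R)$, let $J$ be the transpose, and let $\Phi$ be the set of symmetric matrices.
A quadratic $R$-module $W$ gives the quadratic module $M=W^n$, with $Q_\phi(w)=\beta(w,\frac12\phi w)$.
For $n\geq1$ the isotropic submodules of $W^n$ are the $D^n$ with $D\subset W$ isotropic,
and isometries between such modules $W^n$ come from isometries between the modules $W$.
We write $\omega_{n,W}$, $\omega^D$, $\eta_n$ for $\omega_{W^n}$, $\omega^{D^n}$, $\eta$.
For $n=0$ we put $\omega_{0,W}=\omega^D=\bbC$ for all $D$, and define the new part as before.

Let $V_R=R^{2n}$, with $\langle v,u\rangle=v'\cdot u''-v''\cdot u'$ for $v=(v',v'')$ and $u=(u',u'')$.
Put $G=\Sp(V_R)$ and $V=V_R/\frm V_R$.
For $z=(z',z'')\in W^n\times W^n=V_R\otimes W$, define the Heisenberg operator
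\[
(H(z)f)(w)=\bfe\bigl(\beta(z'',w+\tfrac12z')\bigr)f(w+z').
\]
These operators act irreducibly, $\tr H(z)=0$ for $z\neq0$, and
\[
H(v\otimes w)H(u\otimes w')=\bfe\bigl(\beta(w,\tfrac12\langle v,u\rangle w')\bigr)H(v\otimes w+u\otimes w').
\]
The subspace $\omega^D$ consists of the vectors fixed by $H(V_R\otimes D)$.

Each generator of $\calg$ permutes the $H(z)$ according to an element of $G$ which is independent of $W$.
This gives a surjection $\calg\to G$ whose kernel acts by scalars.
If $W$ is a space, the usual Weil representation of $\Sp_{2n}(k)$ (\cite{Ge})
is the twist of $\omega_{n,W}$ by a linear character $\chi_W$ of $\calg$.
This character is multiplicative in $W$ and trivial for a hyperbolic plane.
In general $W$ has a unique anisotropic reduction $W_0$, which is a space because $\soc(\frm W_0)$ is isotropic.
We twist $\omega_{n,W}$ by $\chi_{W_0}$.
As $\omega_{n,W_0}$ embeds in $\omega_{n,W}$, the twisted action factors through $G$.

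From now on $\omega_{n,W}$ denotes this representation of $G\times\rmO(W)$.
The twist is constant on a Witt class, so it does not change intertwining maps within the class.
We still have $\omega_{n,T\perp U}=\omega_{n,T}\otimes\omega_{n,U}$.
For a space $U$ and a symplectic $k$-space $Y$ of dimension $2m$, we also write $\omega_{Y,U}$ for $\omega_{m,U}$.

\subsection{The correspondence over the residue field}\label{field}
Let $s_\alpha$ and $h_a$ be the Schur functions and the complete symmetric functions,
and let $h_a^\perp$ be the adjoint of multiplication by $h_a$.
We use the result of \cite{P2}, \cite{P3} in the form given in \cite{MQZ} \S1 and theorem 1.4.
The modified Weil representation of \cite{MQZ} is our $\omega_{m,U}$.

\begin{proposition}[Pan, Ma--Qiu--Zou]\label{pan}
Fix a Witt tower $\calu$ of spaces.
The sets $\bigsqcup_{U\in\calu}\cale(\rmO(U))$ and $\bigsqcup_m\cale(\Sp_{2m}(k))$ are divided into series,
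which correspond bijectively.
In two corresponding series, beginning at $\rmO(U_0)$ and $\Sp_{2m_0}(k)$,
the characters are labelled by pairs of partitions:
$\rho(s_\alpha\otimes s_\mu)$ is a character of $\rmO(U)$ with $\dim U=\dim U_0+2|\alpha|+2|\mu|$,
and $\pi(s_\mu\otimes s_\gamma)$ is a character of $\Sp_{2m}(k)$ with $m=m_0+|\mu|+|\gamma|$.
Extend this notation linearly. Then
\begin{equation}\label{amr}
\Hom_{\rmO(U)}\bigl(\rho(s_\alpha\otimes s_\mu),\omega_{m,U}\bigr)
=\sum_{b\geq0}\pi\bigl(h_b^\perp s_\mu\otimes h_{d+b}s_\alpha\bigr),
\end{equation}
where $d=m-m_0-|\alpha|-|\mu|$.
\end{proposition}

The labels come from Hecke algebras of type $B$, so they are compatible with Harish-Chandra induction (\cite{HL}).
Namely, if $U$ is obtained from the space of $\rho(s_\alpha\otimes s_\mu)$ by adding $j$ hyperbolic planes, then
\begin{equation}\label{hc}
\Delta_U\bigl(\rho(s_\alpha\otimes s_\mu)\bigr)=\sum_{a+b=j}\rho(h_as_\alpha\otimes h_bs_\mu).
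\end{equation}
For $\bar\pi=\pi(s_\mu\otimes s_\gamma)$ and $i\geq1$, we define
\begin{equation}\label{rhoi}
\rho^{(i)}(\bar\pi)=\rho(s_{\gamma^{(i)}}\otimes s_\mu),\qquad
\gamma^{(i)}=(\gamma_1+1,\ldots,\gamma_{i-1}+1,\gamma_{i+1},\gamma_{i+2},\ldots).
\end{equation}

\subsection{The main results}
The first two theorems hold in the generality of Section~\ref{modules}.

\begin{theorem}\label{invariants}
For every quadratic module $M$, the space $\omega_M^\calg$ is spanned by the functions $1_L$ with $L$ Lagrangian.
\end{theorem}

\begin{theorem}\label{duality}
Each $\eta(\sigma)$ is zero or irreducible.
An irreducible representation $\pi$ of $\calg$ which occurs in some $\omega_N$ is isomorphic to $\eta(\sigma)$
for a unique pair $(M,\sigma)$.
It occurs in $\omega_N$ if and only if $M$ is isometric to a reduction of $N$,
and $\Hom_\calg(\pi,\omega_M)\simeq\sigma$.
\end{theorem}

For the third theorem we return to Subsection~\ref{symplectic} and fix a Witt class $\calw$.
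If $\tau\in\cale(\rmO(T))$ is pure, the spaces $U$ with $T\perp U\in\calw$ form a Witt tower,
and (\ref{rhoi}) is taken with respect to this tower.

\begin{theorem}\label{main}
Let $\Psi_\tau$ be the functor (\ref{Psi}).
\begin{enumerate}
\item[(i)] The map $(\tau,\bar\pi)\mapsto\Psi_\tau(\bar\pi)$ is a bijection
\[
\bigsqcup_{\tau\text{ pure},\ c(\tau)\leq n}\cale\bigl(\Sp_{2n-2c(\tau)}(k)\bigr)\longrightarrow\cale(\Sp_{2n}(R)).
\]
\item[(ii)] We have $\Psi_\tau(\bar\pi)=\eta_n(\tau*\rho^{(1)}(\bar\pi))$, and its degree is
\[
\bar\pi(1)\,\tau(1)\,\frac{|T|^n}{|\rmO(T)|}\prod_{j=n-c(\tau)+1}^n(1-q^{-2j}).
\]
\item[(iii)] For every $W\in\calw$,
\[
\Theta_W(\Psi_\tau(\bar\pi))=\sum_{i\geq1}(-1)^{i-1}\Delta_W\bigl(\tau*\rho^{(i)}(\bar\pi)\bigr).
\]
\end{enumerate}
\end{theorem}

The proofs go through four stages.
\begin{itemize}
\item M\"obius inversion shows that a new invariant vector is supported on the socle.
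This forces it to vanish (Proposition~\ref{nonew}), and the first two theorems follow.
\item Clifford theory for Eichler transformations gives the factorization $\tau*\rho$ (Proposition~\ref{jordan}).
\item A trace computation gives the degree of $\eta_n(\tau)$ for pure $\tau$ (Proposition~\ref{pure}).
\item We show that $\eta_n$ and a virtual version of it commute with the factorization (Proposition~\ref{commute}),
and then apply Proposition~\ref{pan}.
\end{itemize}


\section{Invariants and First Occurrence}\label{invsec}

\subsection{New invariant vectors}
In this subsection $f\in\omega_M^\calg$ is a function such that
\begin{equation}\label{zero}
\sum_{v\in D}f(v)=0\quad\text{for every isotropic submodule }D\neq0.
\end{equation}
For a finite $A$-module $C$, let $C^\circ=\{\,v\mid Av=C\,\}$,
and let $\mu(C)$ be the M\"obius function of the interval $[0,C]$ in the lattice of submodules.
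Recall that $\mu(C)\neq0$ if and only if $C$ is semisimple.
We have $\mu(C)=-1$ for $C$ simple, and $\mu(C)=1$ for a sum of two non-isomorphic simple modules.

\begin{lemma}\label{mobius}
The function $f$ is supported on isotropic vectors.
If $C$ is an isotropic submodule, then $f$ is constant on $C^\circ$ and $\sum_{v\in C^\circ}f(v)=\mu(C)f(0)$.
\end{lemma}
\begin{proof}
The first claim expresses invariance under $\Phi$.
Two generators of a cyclic module over a finite ring differ by a unit (\cite{Ba} lemma 6.4),
so $f$ is constant on $C^\circ$.
Every submodule $D\subset C$ is the disjoint union of the sets $D'^\circ$ with $D'\subset D$.
Hence the last claim follows from (\ref{zero}) by M\"obius inversion.
\end{proof}

The lemma includes the case where $C$ is not cyclic and the sum is empty.

\begin{proposition}\label{nonew}
If $M\neq0$, then $f=0$.
\end{proposition}
\begin{proof}
Suppose that $f\neq0$.
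By Lemma~\ref{mobius} we may assume that $f(0)=1$, and then:
\begin{enumerate}
\item[(a)] $f$ is supported on the socle of $M$;
\item[(b)] if $Av$ is simple, then $f(v)=-1/(|Av|-1)$ for $v$ isotropic, and $f(v)=0$ otherwise;
\item[(c)] every semisimple isotropic submodule is cyclic.
\end{enumerate}
The function $f$ is fixed by the full Fourier transform $(1,1)$.
By (a) it is therefore invariant under translation by $(\soc M)^\perp$, so it equals $1$ on this submodule.
By (b), $(\soc M)^\perp$ has no simple submodule.
Thus $M$ is semisimple.

Let $\iota$ be a symmetric idempotent with $\iota M\neq0$.
Evaluating $(\iota,a)\cdot f=f$ at $0$ gives
\begin{equation}\label{big}
\sum_{v\in\iota M}f(v)=|\iota M|^{1/2}>1.
\end{equation}
Choose a primitive idempotent $\iota_1$ with $\iota_1M\neq0$, and let $Z_1$ be the simple quotient of $A\iota_1$.
As $M$ is semisimple, every nonzero vector of $\iota_1M$ generates a copy of $Z_1$.
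\begin{enumerate}
\item[(1)] Suppose that $\iota_1$ is symmetric.
Then (b) contradicts (\ref{big}) for $\iota=\iota_1$.

\item[(2)] Suppose that $\iota_1$ is not symmetric.
Choose a primitive idempotent $\iota_2$, orthogonal to $\iota_1$, with $\iota_2A\simeq\iota_1^JA$.
Let $Z_2\not\simeq Z_1$ be the simple quotient of $A\iota_2$.
Since $J^2$ is inner, $\iota_2^JA\simeq\iota_1A$, and so $\iota=\iota_1+\iota_2$ is symmetric.
Let $t_j$ be the number of nonzero isotropic vectors in $\iota_jM$, divided by $|Z_j|-1$.

Let $v_j\in\iota_jM$ be nonzero.
If $v_1+v_2$ is isotropic, then so are $v_1$ and $v_2$, and Lemma~\ref{mobius} gives
$f(v_1+v_2)=(|Z_1|-1)^{-1}(|Z_2|-1)^{-1}$.
Hence
\[
\sum_{v\in\iota M}f(v)\leq1-t_1-t_2+t_1t_2 .
\]
Now $\iota_1^J$ kills the $Z_1$-isotypic component $A\iota_1M$, so $\beta$ vanishes on it.
Its isotropic vectors therefore form an isotropic submodule $C$.
By (c), $C$ is a quotient of the simple factor $\bar A$ of $A/\mathrm{rad}\,A$ which belongs to $Z_1$.
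Thus $|\iota_1C|\leq|\iota_1\bar A|=|Z_1|$, that is, $t_1\leq1$.
The sum above is then at most $1$, contrary to (\ref{big}).\qedhere
\end{enumerate}
\end{proof}

\subsection{Proofs of the first two theorems}

\begin{proof}[Proof of Theorem~\ref{invariants}]
We use induction on $|M|$, the case $M=0$ being trivial.
By Lemma~\ref{easy} it suffices to show that a vector $f\in\omega_M^\calg$ orthogonal to all $1_L$ is zero.
Let $D\neq0$ be isotropic.
The map $j_D$ sends characteristic functions of Lagrangians to functions of the same kind.
So the invariant vector $j_D^*f$ is orthogonal to all of them, and it vanishes by induction.
Its value at $0$ is $\sum_{v\in D}f(v)$.
Hence (\ref{zero}) holds, and Proposition~\ref{nonew} applies.
\end{proof}

\begin{corollary}
The polynomial invariants of degree $N$ of the Clifford--Weil group of $M$ are spanned by
the complete weight enumerators of the self-dual isotropic codes in $M^N$.
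\end{corollary}
\begin{proof}
Apply Theorem~\ref{invariants} to $M^N$ and project $\omega_M^{\otimes N}$ to the symmetric power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{duality}]
By Theorem~\ref{invariants}, the space $\Hom_\calg(\omega_M,\omega_N)$ is spanned by the maps (\ref{goursat}).
Compose such a map on both sides with the orthogonal projections to the new parts.
The result is zero unless $D=D'=0$.
So $\Hom_\calg(\omega_M^\new,\omega_N^\new)$ is spanned by the isometries $M\to N$.

In particular, the new parts of non-isometric modules have no common constituent,
and $\End_\calg(\omega_M^\new)$ is the image of $\bbC[\rmO(M)]$.
By the double commutant theorem, the nonzero $\eta(\sigma)$ are irreducible and pairwise non-isomorphic.
By (\ref{span}), the constituents of $\omega_N$ are those of the new parts of the reductions of $N$.
Finally, no proper reduction of $M$ is isometric to $M$.
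So the $\eta(\sigma)$-isotypic part of $\omega_M$ is new, and it equals $\eta(\sigma)\otimes\sigma$.
\end{proof}

\begin{corollary}\label{bijection}
Let $G=\Sp_{2n}(R)$, and let $\calw$ be a Witt class.
Then $\eta_n$ is a bijection onto $\cale(G)$ from the set of pairs $(W,\sigma)$ with $W\in\calw$ and $\eta_n(\sigma)\neq0$.
Moreover Theorem~B holds.
\end{corollary}
\begin{proof}
For $n=0$ the only such pair is the anisotropic module with its trivial character.
For $n\geq1$, we only have to show that every $\pi$ occurs for some $W\in\calw$.
The hyperbolic module $W'=R\oplus\Hom(R,\bbQ/\bbZ)$ is Witt equivalent to $0$,
and $G$ acts faithfully on $V_R\otimes W'$.
So only the identity of $G$ acts on $\omega_{n,W'}$ as a scalar.
Hence, for any $W\in\calw$, the representation $\omega_{n,W}\otimes\omega_{n,W'}^{\otimes N}$ contains $\pi$ when $N$ is large.
\end{proof}


\section{Chains and Pure Characters}\label{chains}
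From now on $R$ is as in Subsection~\ref{symplectic}, and $W$ is a quadratic $R$-module.

\subsection{Eichler transformations}\label{eichler}
Fix a nontrivial additive character $\psi$ of $k$.
For $w\in W$ and $s\in\soc W$, define $b(w,s)\in k$ by $\bfe(\beta(w,ts))=\psi(t\,b(w,s))$ for all $t\in k$.
This is a perfect pairing of $W/\frm W$ with $\soc W$.
Its restriction to $\soc W$ is symmetric and may be degenerate.
For $i,s\in\soc W$ with $b(i,i)=b(i,s)=0$, we have the isometry
\[
E(i,s)\colon w\mapsto w+b(w,i)s-b(w,s)i-\tfrac12b(s,s)b(w,i)i .
\]

Let $S\subset\soc W$ be a subspace, let $I=S\cap S^\perp$ be its radical, and write $S=I\oplus U$.
Then $U$ is a space and $W=U^\perp\perp U$. Define
\[
\Gamma(S)=\{\,h\in\rmO(W)\mid(h-1)W\subset S\,\}=\{\,h\in\rmO(W)\mid(h-1)S^\perp=0\,\}.
\]
Here $h-1$ is a map from $W/S^\perp=S^*$ to $S$.
Both the isometry condition and the group law are expressed by the form on $S$ alone.
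So $\Gamma(S)$ is isomorphic to the pointwise stabilizer of $I$ in the orthogonal group of the space $I\oplus U\oplus I^*$.
The standard description of that group gives the following facts.
\begin{itemize}
\item $\Gamma(S)=N(S)\rtimes\rmO(U)$, where $N(S)$ is generated by the $E(i,s)$ with $i\in I$ and $s\in S$.
The group $N(S)$ is transitive on the complements of $I$ in $S$.
\item $N(S)$ is a central extension of $I\otimes U$ by $\Gamma(I)\simeq\bigwedge^2I$.
The commutator of $E(i,u)$ and $E(i',u')$ is $E(i,b(u,u')i')$.
\item The characters of $\Gamma(I)$ are $\psi_\xi\colon E(i,i')\mapsto\psi(\xi(i,i'))$,
where $\xi$ is an alternating form on $I$.
\end{itemize}
Let $B(S,\xi)$ be generated by $\Gamma(I)$ and the $E(i,s)$ with $i\in\Rad\xi$ and $s\in S$.
It is the preimage of the centre of $N(S)/\ker\psi_\xi$.
Its linear characters extending $\psi_\xi$ are
\[
\psi_{\xi,y}\colon E(i,s)\mapsto\psi(y(i,s))\qquad(i\in\Rad\xi,\ s\in S),
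\]
where $y\colon\Rad\xi\times S/I\to k$ is bilinear.

The operators $H(V\otimes I)$ commute.
So $\omega_{n,W}=\bigoplus_x\omega_x$, where $x$ runs over $\Hom(I,V)$
and $H(v\otimes i)$ acts on $\omega_x$ by $\psi(\langle v,x(i)\rangle)$.
All the $\omega_x$ have the same dimension.
If $h$ stabilizes $I$, then $(g,h)$ maps $\omega_x$ to $\omega_{gxh^{-1}}$.

\begin{lemma}\label{action}
For $i\in I$ and $s\in S$, the element $E(i,s)$ acts on $\omega_x$ as $H(x(i)\otimes s)$.
In particular $\Gamma(I)$ acts on $\omega_x$ by $\psi_\xi$, where $\xi=x^*\langle\,,\rangle$.
\end{lemma}
\begin{proof}
The operator $q^{-2n}\sum_{u,v\in V}\psi(-\langle v,u\rangle)H(u\otimes s+v\otimes i)$
acts on $\omega_x$ as $H(x(i)\otimes s)$.
It sends $f$ to the function whose value at $w\in W^n$ is
\[
q^{-2n}\sum_{u,v}\psi\Bigl(v''\cdot\bigl(u'+b(w,i)\bigr)+u''\cdot\bigl(b(w,s)+\tfrac12b(s,s)u'-v'\bigr)\Bigr)f(w+u's+v'i).
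\]
Summing over $v''$ and $u''$ leaves $f(E(i,-s)w)=f(E(i,s)^{-1}w)$.
\end{proof}

\subsection{Chains}
A \emph{chain} on $W$ is a sequence $\frc=(\xi_j,y_j)_{1\leq j\leq r}$ built as follows.
Start with $S_1=\soc W$.
Given $S_j$ with radical $I_j$, choose an alternating form $\xi_j$ on $I_j$
and a bilinear map $y_j\colon\Rad\xi_j\times S_j/I_j\to k$, and put
\[
S_{j+1}=\{\,s\in S_j\mid y_j(\Rad\xi_j,s)=0\,\}.
\]
Stop at the first index $r$ with $y_r=0$. Thus
\[
I_1\subset\cdots\subset I_r\subset S_r\subsetneq\cdots\subsetneq S_1.
\]
Let $P_j\subset\rmO(W)$ be the stabilizer of the first $j$ terms, and put $P=P_r$.
Let $B$ be the group generated by the groups $B_j=B(S_j,\xi_j)$.
The chain is \emph{admissible} if the characters $\psi_{\xi_j,y_j}$ extend to a linear character $\psi_\frc$ of $B$.
In that case, comparing two of these characters on common elements $E(i,s)$ shows that, for $j<l$,
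\begin{equation}\label{compatible}
\xi_l|_{I_j}=\xi_j,\qquad\Rad\xi_j\subset\Rad\xi_l,\qquad y_l(\Rad\xi_j,S_l)=0.
\end{equation}

\begin{lemma}\label{clifford}
If $\frc$ is admissible, then $B$ and $\Gamma(S_r)$ are normal subgroups of $P$.
Let $\cale(P,\frc)$ be the set of irreducible representations of $P$ on which $B$ acts by $\psi_\frc$.
Then induction is a bijection
\[
\bigsqcup_\frc\cale(P,\frc)\longrightarrow\cale(\rmO(W)),
\]
where $\frc$ runs over representatives of the $\rmO(W)$-orbits of admissible chains.
\end{lemma}
\begin{proof}
An element of $\Gamma(S_{j+1})$ acts trivially on $I_j$ and on $S_j/S_{j+1}$, so it fixes $(\xi_j,y_j)$.
By induction $\Gamma(S_{j+1})\subset P_j$.
Hence $\Gamma(S_r)\subset P$ and $B_j\subset P_{j-1}$.

Take a nonzero $\psi_\frc$-eigenvector $f$ in some representation of $\rmO(W)$.
If $h\in B\cap P_{j-1}$, then $hf$ is an eigenvector for the character attached to $h\cdot(\xi_j,y_j)$.
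It is also a multiple of $f$, so $h\in P_j$.
Thus $B\subset P$. Normality is clear.

Now apply Clifford's theorem twice: to the abelian normal subgroup $\Gamma(I_j)$ of $P_{j-1}$,
and then to the normal subgroup $B_j$ of the stabilizer of $\xi_j$.
It shows that $\cale(P_{j-1})$ is parametrized, through induction, by the orbits of pairs $(\xi_j,y_j)$
together with an irreducible representation of $P_j$ on which $B_j$ acts by $\psi_{\xi_j,y_j}$.
We repeat this for $j=1,2,\ldots$.
A chain reached from a character of $\rmO(W)$ is admissible, because the last representation consists of joint eigenvectors.
Conversely, let $\theta\in\cale(P,\frc)$.
Since $P_j$ normalizes $B_j$ and fixes $\psi_{\xi_j,y_j}$, the group $B_j$ acts on $\Ind_P^{P_j}\theta$ by this character.
So $\theta$ is reached.
\end{proof}

\subsection{The factorization}
A chain is \emph{pure} if $S_r=I_r$.
An irreducible character $\tau$ is \emph{pure} if its chain is pure, and then we put
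\[
c(\tau)=\dim I_r-\tfrac12\operatorname{rank}\xi_r.
\]
There is an injection $x\colon I_r\to V$ with $x^*\langle\,,\rangle=\xi_r$ if and only if $n\geq c(\tau)$.

Let $\tau=\Ind_{P_T}^{\rmO(T)}\theta$ be pure, with chain $\frc_T$ on $T$ and $\theta\in\cale(P_T,\frc_T)$.
Write $I=I_r$ and $\xi=\xi_r$, and let $Y$ be the symplectic space $I/\Rad\xi$.
Let $U$ be a space and $W=T\perp U$.
Adding $U$ to each $S_j$ and extending each $y_j$ by zero, we obtain a chain $\frc$ on $W$ with last term $S=I\oplus U$.
Since $N=N(S)$ is transitive on the complements of $I$ in $S$,
\begin{equation}\label{product}
P=N\cdot(P_T\times\rmO(U)),\qquad N\cap(P_T\times\rmO(U))=\Gamma(I).
\end{equation}

Let $\kappa=\omega_{Y,U}$.
We let $N$ act on $\kappa$ by $\psi_\xi$ on $\Gamma(I)$ and by $E(i,u)\mapsto H(\bar i\otimes u)$.
By the Stone--von Neumann theorem, this is the only irreducible representation of $N$ lying over $\psi_{\xi,0}$.
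We let $P_T\times\rmO(U)$ act on $\kappa$ through $\Sp(Y)\times\rmO(U)$.
For $\rho\in\cale(\rmO(U))$, the two actions of $\Gamma(I)$ on $\theta\otimes\rho\otimes\kappa$ agree.
So this space is a representation of $P$, and we define
\[
\tau*\rho=\Ind_P^{\rmO(T\perp U)}(\theta\otimes\rho\otimes\kappa).
\]

\begin{proposition}\label{jordan}
The map $((T,\tau),(U,\rho))\mapsto(T\perp U,\tau*\rho)$ is a bijection
from the isometry classes of such data onto the isometry classes of all pairs $(W,\sigma)$ with $\sigma\in\cale(\rmO(W))$.
\end{proposition}
\begin{proof}
By (\ref{compatible}), the group $B$ of $\frc$ is generated by the corresponding group for $\frc_T$ and by $B(S,\xi)$.
The first of these acts trivially on $Y$.
So $\frc$ is admissible, and $B$ acts on $\theta\otimes\rho\otimes\kappa$ by $\psi_\frc$.
Conversely, a representation $\Omega$ of $P$ on which $B$ acts by $\psi_\frc$ equals $\Hom_N(\kappa,\Omega)\otimes\kappa$.
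By (\ref{product}) it follows that $(\theta,\rho)\mapsto\theta\otimes\rho\otimes\kappa$ is a bijection
from $\cale(P_T,\frc_T)\times\cale(\rmO(U))$ onto $\cale(P,\frc)$.

Given any admissible chain on a module $W$, choose a complement $U$ of $I_r$ in $S_r$ and put $T=U^\perp$.
Every $S_j$ contains $U$, and every $y_j$ vanishes on $U$.
So the chain comes from an admissible pure chain on $T$.
Any two choices of $U$ are conjugate under $N(S_r)\subset P$.
The proposition now follows from Lemma~\ref{clifford}.
\end{proof}


\section{The Correspondence I: Pure Case}\label{puresec}

\subsection{Two vanishing lemmas}
Write $\omega=\omega_{n,W}$.
For a subspace $S\subset\soc W$, let $\omega(S)$ be the orthogonal complement
of the sum of the $\omega^D$ with $0\neq D\subset S$.
A nonzero submodule meets the socle, so $\omega(\soc W)=\omega^\new$.

\begin{lemma}\label{local}
Let $\frc$ be an admissible chain, and let $D\subset\soc W$ be an isotropic subspace not contained in $S_r$.
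Then some $h\in B$ with $\psi_\frc(h)\neq1$ acts trivially on $D$ and on $\omega^D$.
Consequently $\omega^\new$ and $\omega(S_r)$ have the same $\psi_\frc$-eigenspace.
\end{lemma}
\begin{proof}
Take $j$ with $D\subset S_j$ and $D\not\subset S_{j+1}$.
Choose $i\in\Rad\xi_j$ and $s\in D$ with $\psi(y_j(i,s))\neq1$, and let $h=E(i,s)$.
For $w\in D^\perp$ we have $hw=w+b(w,i)s$.
So $h$ is trivial on $D$ and on $D^\perp/D$.
It follows that every $\psi_\frc$-eigenvector is orthogonal to $\omega^D$.
\end{proof}

\begin{lemma}\label{trace}
If $h\in\rmO(W)$ stabilizes $S$ and $(h-1)S^\perp\cap S\neq0$, then $h$ has trace zero on $\omega(S)$.
\end{lemma}
\begin{proof}
Choose $w\in S^\perp$ such that $i=hw-w$ is a nonzero element of $S$.
As $i\in S^\perp$, the line $ki$ is isotropic.
For $v\in V_R$ the operator $H(v\otimes w)$ commutes with $H(V\otimes S)$, so it preserves $\omega(S)$.
Since $\langle v,v\rangle=0$,
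\[
H(v\otimes w)^{-1}\,h\,H(v\otimes w)=H(v\otimes i)\,h .
\]
Thus $h$ and $H(v\otimes i)h$ have the same trace on $\omega(S)$.
The average of $H(v\otimes i)$ over $v$ is the projection to $\omega^{ki}$, which vanishes on $\omega(S)$.
\end{proof}

\subsection{The degree of the lift}

\begin{lemma}\label{unipotent}
Let $\frc$ be admissible and $h\in P\cap\Gamma(S_1)$.
Then $(h-1)S_j^\perp\subset I_{j-1}$ for $1\leq j\leq r$, where $I_0=0$.
\end{lemma}
\begin{proof}
The case $j=1$ is the definition of $\Gamma(S_1)$.
Assume the claim for $j$ and all such $h$.
Let $i\in\Rad\xi_j\subset S_j^\perp$.
Then $hi-i\in I_{j-1}\cap\Rad\xi_j$, and $y_j$ vanishes on this intersection by (\ref{compatible}).
Hence $y_j(i,s)=y_j(hi,hs)=y_j(i,hs)$ for $s\in S_j$, which means that $(h-1)S_j\subset S_{j+1}$.
Since $I_j^\perp=S_j+S_j^\perp$, we get $(h-1)I_j^\perp\subset S_{j+1}$.
Applying this to $h^{-1}$ and taking adjoints gives $(h-1)S_{j+1}^\perp\subset I_j$.
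\end{proof}

\begin{proposition}\label{pure}
Let $\tau\in\cale(\rmO(T))$ be pure, and let $n\geq c=c(\tau)$. Then
\[
\dim\eta_n(\tau)=\tau(1)\frac{|T|^n}{|\rmO(T)|}\prod_{j=n-c+1}^n(1-q^{-2j}).
\]
\end{proposition}
\begin{proof}
Write $\tau=\Ind_P^{\rmO(T)}\theta$ with $\theta\in\cale(P,\frc)$, and put $I=I_r=S_r$ and $\xi=\xi_r$.
Let $t$ be the character of $P$ on the common $\psi_\frc$-eigenspace of $\omega^\new$ and $\omega(I)$. Then
\[
t(h)=\frac1{|B|}\sum_{h'\in B}\overline{\psi_\frc(h')}\,\tr(hh'),
\]
where the traces may be taken on either of these two spaces.

If $h\notin\Gamma(S_1)$, then $(h-1)S_1^\perp$ is a nonzero submodule, so it meets the socle $S_1$.
By Lemma~\ref{trace}, the character of $\omega^\new$ is therefore supported on $\Gamma(S_1)$.
As $B\subset\Gamma(S_1)$, the same holds for $t$.
If $h\in P\cap\Gamma(S_1)$, then $(h-1)I^\perp\subset I$ by Lemma~\ref{unipotent}.
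By Lemma~\ref{trace} again, its trace on $\omega(I)$ vanishes unless $h\in\Gamma(I)$.
Since $\Gamma(I)\subset B$, we conclude that $t$ is supported on $B$,
and that $|B|\,t(1)$ is $|\Gamma(I)|$ times the dimension of the $\psi_\xi$-eigenspace of $\omega(I)$.

Now $\omega(I)$ is the sum of the $\omega_x$ with $x$ injective.
Put $d=\dim I$.
Each $\omega_x$ has dimension $|T|^nq^{-2nd}$, and $|\Gamma(I)|=q^{d(d-1)/2}$.
Choosing the images of a basis of $I$ one at a time, we find that
the number of injections with $x^*\langle\,,\rangle=\xi$ is
\[
q^{2nd-d(d-1)/2}\prod_{j=n-c+1}^n(1-q^{-2j}).
\]
So Lemma~\ref{action} gives $|B|\,t(1)=|T|^n\prod_j(1-q^{-2j})$.
Finally, by Frobenius reciprocity,
$\dim\eta_n(\tau)=\langle t,\theta\rangle_P=\theta(1)|B|\,t(1)/|P|$,
and $\theta(1)/|P|=\tau(1)/|\rmO(T)|$.
\end{proof}


\section{The Correspondence II: General Case}\label{generalsec}

\subsection{The virtual new part}
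For a $k$-vector space $D$, let $\St_D$ be the Steinberg representation of $\GL(D)$.
If $D'\neq0$ and $h\in\GL(D')$, then
\begin{equation}\label{steinberg}
\sum_{D}(-1)^{\dim D}\St_D(h)=0=\sum_{D}(-1)^{\dim D'/D}\St_{D'/D}(h),
\end{equation}
where $D$ runs over the $h$-stable subspaces of $D'$.
This is the identity $\sum_j(-1)^je_jh_{m-j}=0$, read in terms of unipotent characters of $\GL_m(k)$.

Define a virtual representation of $G\times\rmO(W)$ by
\[
\omega^\vir_{n,W}=\sum_{j\geq0}(-1)^j\bigoplus_{\dim D=j}\St_D\otimes\,\omega^D,
\]
where $D$ runs over the isotropic subspaces of $\soc W$ and $\rmO(W)$ permutes the summands.
Write $\omega^\vir_{n,W}=\sum_\sigma\eta_n^\vir(\sigma)\otimes\sigma$.

\begin{lemma}\label{inversion}
We have $\omega_{n,W}=\sum_{(W',\sigma)}\eta_n^\vir(\sigma)\otimes\Delta_W(\sigma)$.
\end{lemma}
\begin{proof}
The trace of $(g,h)$ on the right side is the sum of its traces on the $\omega^\vir_{n,W_D}$
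for the $h$-stable isotropic submodules $D$.
This equals
\[
\sum_{D'}\tr\bigl((g,h)\mid\omega^{D'}\bigr)\sum_{\frm D'\subset D\subset D'}(-1)^{\dim D'/D}\St_{D'/D}(h),
\]
where $D$ and $D'$ are isotropic and $h$-stable.
By (\ref{steinberg}) only $D'=0$ contributes.
\end{proof}

\begin{lemma}\label{residual}
Fix a Witt tower $\calu$ and $m\geq0$. For $\bar\pi\in\cale(\Sp_{2m}(k))$,
\[
\eta_m\bigl(\rho^{(1)}(\bar\pi)\bigr)=\bar\pi,\qquad\eta_m^\vir\bigl(\rho^{(i)}(\bar\pi)\bigr)=(-1)^{i-1}\bar\pi\quad(i\geq1).
\]
Each of $\eta_m$, $\eta_m^\vir$ vanishes on all the remaining irreducible characters of the groups $\rmO(U)$, $U\in\calu$.
\end{lemma}
\begin{proof}
By (\ref{amr}) and Pieri's rule, $\bar\pi=\pi(s_\mu\otimes s_\gamma)$ can be paired with
$\rho(s_{\alpha'}\otimes s_{\mu'})$ only if $\alpha'\supset\gamma^{(1)}$ and $\mu'\supset\mu$,
and it is so paired when both are equalities.
Thus $\rho^{(1)}(\bar\pi)$ is its first occurrence, and Corollary~\ref{bijection} gives the claims about $\eta_m$.

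For $d\in\bbZ$, let $\mathsf S_d$ be Bernstein's operator $s_\alpha\mapsto s_{(d,\alpha_1,\alpha_2,\ldots)}$,
where the right side is a Jacobi--Trudi determinant.
We have $\mathsf S_d=\sum_j(-1)^jh_{d+j}e_j^\perp$ (\cite{Ma} I.5, example 29), so that
$\sum_a\mathsf S_{d+a}h_a^\perp=h_d$.
By Lemma~\ref{inversion} and (\ref{hc}), the left side of (\ref{amr}) equals
\[
\sum_{a,b}\eta_m^\vir\bigl(\rho(h_a^\perp s_\alpha\otimes h_b^\perp s_\mu)\bigr).
\]
These equations determine $\eta_m^\vir$ by induction on $\dim U$.
By the identity above, their solution is
\[
\eta_m^\vir\bigl(\rho(s_\alpha\otimes s_\mu)\bigr)=\pi(s_\mu\otimes\mathsf S_ds_\alpha),\qquad d=m-m_0-|\alpha|-|\mu|.
\]
Reorder the rows of the determinant.
Either $\mathsf S_ds_\alpha=0$, or $(d,\alpha)=(\gamma_i-i+1,\gamma^{(i)})$ for a unique pair $(\gamma,i)$,
and then $\mathsf S_ds_\alpha=(-1)^{i-1}s_\gamma$.
\end{proof}

\subsection{Reduction to the residue field}
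Fix $\calw$.
Let $\tau$ be pure, with $T,P_T,\theta,I,\xi,Y$ as in Section~\ref{chains}, and suppose that $n\geq c=c(\tau)$.
Choose a subspace $X\subset V$ isometric to $(I,\xi)$.
By Witt's theorem it is unique up to the action of $G$.
Let $G_X$ be its stabilizer in $G$, and put $X_0=X\cap X^\perp$.
Then $G_X$ acts on the symplectic space $V_X=X^\perp/X_0$, which has dimension $2n-2c$.
Let $\nu$ be the character of $G_X$ given by the quadratic residue symbol of the determinant on $X_0$.
Define a representation of $G_X$ by
\[
M_\tau=\Hom_{P_T}\Bigl(\theta,\bigoplus_x(\omega_{n,T})_x\Bigr),
\]
where $x$ runs over the isometries from $(I,\xi)$ onto $X$.
All spaces $U$ with $T\perp U\in\calw$ have dimension of the same parity $\epsilon$.
For a representation $\bar\pi$ of $\Sp(V_X)$, put
\begin{equation}\label{Psi}
\Psi_\tau(\bar\pi)=\Ind_{G_X}^G\bigl(M_\tau\otimes\nu^\epsilon\otimes\bar\pi\bigr).
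\end{equation}

\begin{proposition}\label{commute}
Let $T\perp U\in\calw$ and $\rho\in\cale(\rmO(U))$.
If $n<c$, then $\eta_n(\tau*\rho)$ and $\eta_n^\vir(\tau*\rho)$ are zero.
If $n\geq c$, then
\[
\eta_n(\tau*\rho)=\Psi_\tau\bigl(\eta_{n-c}(\rho)\bigr),\qquad
\eta_n^\vir(\tau*\rho)=\Psi_\tau\bigl(\eta^\vir_{n-c}(\rho)\bigr).
\]
\end{proposition}
\begin{proof}
Let $W=T\perp U$ and $\omega=\omega_{n,W}$, and let $S,P,N,\kappa$ be as in the definition of $\tau*\rho$.
For every representation $\Omega$ of $\rmO(W)$, Frobenius reciprocity and (\ref{product}) give
\begin{equation}\label{frobenius}
\Hom_{\rmO(W)}(\tau*\rho,\Omega)=\Hom_{P_T\times\rmO(U)}\bigl(\theta\otimes\rho,\Hom_N(\kappa,\Omega)\bigr).
\end{equation}
The right side makes sense for representations of $P$, and depends only on their $\psi_\frc$-eigenspaces.
We compute it in four steps.

(1) By Lemma~\ref{local} we may replace $\omega^\new$ by $\omega(S)$.
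By the same lemma, the projection to the $\psi_\frc$-eigenspace kills every summand $\St_D\otimes\,\omega^D$ with $D\not\subset S$.
So in $\omega^\vir$ we need only keep the terms with $D\subset S$.
Since $H(V\otimes I)$ commutes with $H(V\otimes S)$, all the remaining spaces are graded by $x\in\Hom(I,V)$.
Here
\[
\omega_x=(\omega_{n,T})_x\otimes\omega_{V,U}.
\]
We write $\omega_x^D=\omega_x\cap\omega^D$.

(2) Suppose that $D_1=\ker x\neq0$.
Then $\omega_x=\omega_x^{D_1}$, so $x$ contributes nothing to $\omega(S)$.
Let $(g,h)\in G\times P$ fix $x$.
Then $D_1$ is $h$-stable, and $\omega_x^D=\omega_x^{D+D_1}$.
For an $h$-stable isotropic $D'\subset S$ containing $D_1$, let $a(D')$ be the sum of $(-1)^{\dim D}\St_D(h)$
over the $h$-stable $D$ with $D+D_1=D'$.
By (\ref{steinberg}), the sum of $a(D'')$ over the $h$-stable $D''$ between $D_1$ and $D'$ is zero.
By induction every $a(D')$ is zero.
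Hence the non-injective $x$ contribute nothing to the virtual character either.

(3) Suppose that $x$ is injective, with image $X'$.
Then $\omega_x^D=0$ unless $D\cap I=0$.
In that case $D$ is the graph of a linear map $\varphi\colon D_0\to I$, with $D_0\subset U$ isotropic.
The space $\omega_x^D$ is then the eigenspace of $H(V\otimes D_0)$ in $\omega_x$ for the character
\[
v\otimes u\mapsto\psi(-\langle v,x\varphi(u)\rangle).
\]
As $\varphi$ varies, each character trivial on $X'^\perp\otimes D_0$ appears exactly once.
So the sum of the $\omega_x^D$ for fixed $D_0$ is direct,
and it is the space $\omega_x[D_0]$ of vectors in $\omega_x$ fixed by $H(X'^\perp\otimes D_0)$.

Therefore the part of $\omega(S)$ in degree $x$ is the orthogonal complement of $\sum_{D_0\neq0}\omega_x[D_0]$,
and the part of the virtual representation in degree $x$ is
\[
\sum_j(-1)^j\bigoplus_{\dim D_0=j}\St_{D_0}\otimes\,\omega_x[D_0].
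\]
These identifications are $G\times P$-equivariant when $D_0$ is regarded as a subspace of $S/I$.

(4) We apply $\Hom_N(\kappa,-)$.
The group $N$ fixes every $x$ and every $D_0$.
By Lemma~\ref{action}, only the $x$ with $x^*\langle\,,\rangle=\xi$ contribute.
There are no such injections if $n<c$, which proves the first claim.
Otherwise their images form the $G$-orbit of $X$,
and the result is induced from the representation of $G_X$ given by those $x$ with image $X$.

For such an $x$, Lemma~\ref{action} shows that the $\kappa$-isotypic part of $\omega_{V,U}$
is the space of vectors fixed by $H(X_0\otimes U)$.
We have $X_0^\perp/X_0=(X/X_0)\perp V_X$, and $G_X$ preserves both summands.
By the restriction of the Weil representation to a parabolic subgroup and to an orthogonal sum (\cite{Ge} \S2), this space is
\[
\nu^{\dim U}\otimes\omega_{X/X_0,U}\otimes\omega_{V_X,U}
\]
as a module for $G_X\times\rmO(U)$ and for $H(X_0^\perp\otimes U)$.
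Passing to the vectors fixed by $H(X^\perp\otimes D_0)$ replaces the last factor by its subspace $\omega^{D_0}$.

Fix an isometry $X/X_0\simeq Y$.
Each $x$ then induces an element $\bar x\in\Sp(Y)$, and the operator $\omega_{Y,U}(\bar x)$
spans $\Hom_N(\kappa,\omega_{X/X_0,U})$.
An element $(g,h)\in G_X\times P_T$ carries this operator to the one attached to $gxh^{-1}$, and $\rmO(U)$ fixes it.
So after the replacements made in (1), the two representations $\Hom_N(\kappa,\Omega)$ are
\[
\Ind_{G_X}^G\Bigl(\bigoplus_x(\omega_{n,T})_x\otimes\nu^\epsilon\otimes\omega^\new_{V_X,U}\Bigr)
\quad\text{and}\quad
\Ind_{G_X}^G\Bigl(\bigoplus_x(\omega_{n,T})_x\otimes\nu^\epsilon\otimes\omega^\vir_{V_X,U}\Bigr).
\]
Here $P_T$ acts only on the first factor and $\rmO(U)$ only on the last.
The proposition follows from (\ref{frobenius}).
\end{proof}

\subsection{Proof of the decomposition}

\begin{proof}[Proof of Theorem~\ref{main}]
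The representation $M_\tau$ does not depend on $\calw$.
Proposition~\ref{commute} for $U=0$ gives $\eta_n(\tau)=\Ind_{G_X}^GM_\tau$.
Hence $\Psi_\tau(\bar\pi)$ has degree $\bar\pi(1)\dim\eta_n(\tau)$,
and Proposition~\ref{pure} gives the degree formula.
In particular $\Psi_\tau(\bar\pi)\neq0$.

By Propositions~\ref{jordan} and \ref{commute} and Lemma~\ref{residual},
the characters $\sigma$ in the class $\calw$ with $\eta_n(\sigma)\neq0$ are exactly the $\tau*\rho^{(1)}(\bar\pi)$,
each obtained once, and then $\eta_n(\sigma)=\Psi_\tau(\bar\pi)$.
Together with Corollary~\ref{bijection}, this proves (i) and (ii).

By (i) and the same three results, the multiplicity of $\Psi_\tau(\bar\pi)$ in $\eta_n^\vir(\sigma)$
is $(-1)^{i-1}$ if $\sigma=\tau*\rho^{(i)}(\bar\pi)$, and is zero otherwise.
Now (iii) follows from Lemma~\ref{inversion}.
\end{proof}

\begin{corollary}\label{stable}
Suppose that $R$ is a principal ideal ring and that $W$ is generated by $n\geq1$ elements.
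Then $\eta_n(\sigma)\neq0$ for all $\sigma\in\cale(\rmO(W))$, and the sum (\ref{span}) for $\omega_{n,W}$ is direct.
\end{corollary}
\begin{proof}
If the entries of $w\in W^n$ generate $W$, then $w\notin(D^\perp)^n$ for $D\neq0$.
So $\delta_w$ is new, and it generates the regular representation of $\rmO(W)$.
This proves the first claim, for $W$ and also for all its reductions.
By Lemma~\ref{residual} and Proposition~\ref{commute},
we have $\eta_n^\vir(\sigma)=\eta_n(\sigma)$ whenever $\eta_n(\sigma)\neq0$.
So Lemma~\ref{inversion} gives $\dim\omega_{n,W}=\sum_D\dim\omega^\new_{n,W_D}$.
\end{proof}

\begin{example}
Let $R=\bbZ/p^2$ and $n=1$.
The module $T=0$ gives the characters of $\SL_2(\bbZ/p)$.
The pure characters with $c(\tau)=1$ are as follows.
\begin{enumerate}
\item[(1)] $T=\bbZ/p^2$. There are two forms, each with two characters.
\item[(2)] $T=\bbZ/p^2\perp\bbZ/p$ and $y_1\neq0$. There are four forms, each with $p-1$ characters.
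\item[(3)] $T=(\bbZ/p^2)^2$ and $\xi_1\neq0$. The two forms have $(p-1)(p\mp1)/2$ characters.
\end{enumerate}
Theorem~\ref{main} gives $4p$ characters of degree $(p^2-1)/2$
and $(p-1)(p\mp1)/2$ characters of degree $p(p\pm1)$.
This is the known list of the remaining characters of $\SL_2(\bbZ/p^2)$.

Now take $\tau$ as in (1), and let $W=T\perp U$ with $U$ a hyperbolic plane over $k$.
There are $2p$ lines $D$ with $W_D\simeq T$, and $\tau*\rho^{(2)}(1)$ has degree one.
So $\Theta_W(\Psi_\tau(1))$ has degree $2p-1$.
\end{example}


\section{$K$-types of $p$-adic Theta Lifts}\label{padicsec}

\subsection{Lattices}
Let $F$ be a non-archimedean local field of odd residue characteristic, with ring of integers $\fro$.
Let $\psi_F$ be an additive character of conductor $\fro$, and put $K=\Sp_{2n}(\fro)$ with $n\geq1$.
Let $\bbW$ be a nondegenerate quadratic space over $F$.
A lattice $L\subset\bbW$ is \emph{integral} if it is contained in its dual $L^\vee$.
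Then $\psi_F$ makes $W_L=L^\vee/L$ a quadratic module over every sufficiently large finite quotient of $\fro$.
Its reductions are the $W_{L'}$ with $L'\supset L$ integral.
So all the $W_L$ lie in one Witt class $\calw$.

The Weil representation for $(\Sp_{2n}(F),\rmO(\bbW))$ is realized on the Schwartz space $\cals(\bbW^n)$,
with $\rmO(\bbW)$ acting linearly.
This space is the union of its subspaces $\omega_{n,W_L}$, and the inclusions among them are the maps $j_D$.
We use the splitting of the metaplectic cover over $K$ for which $K$ acts on these subspaces as in Subsection~\ref{symplectic}.
By Corollary~\ref{bijection}, every irreducible smooth representation of $K$ is $\eta_n(\sigma)$
for a unique pair $(W,\sigma)$ with $W\in\calw$.
We need the following standard fact.

\begin{lemma}\label{lift}
Every isometry $W_L\to W_{L'}$ is induced by an element of $\rmO(\bbW)$ which maps $L$ to $L'$.
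\end{lemma}
\begin{proof}
Write $L^\vee$ as the orthogonal sum of a unimodular lattice and a lattice with orthogonal basis $(f_j)$,
whose Gram matrix $C$ satisfies $C^{-1}\equiv0$ modulo the maximal ideal.
Lift the images of the $f_j$ to a tuple $f'$ in $L'^\vee$.
Its Gram matrix is $C+C'$ with $C'$ integral, and the entries of $f'C^{-1}$ lie in $L'$.
By Hensel's lemma there is an integral symmetric matrix $Z$ with $2Z+ZC^{-1}Z=C'$.
Then $f'(1+C^{-1}Z)^{-1}$ is another lift, with Gram matrix $C$.
Its span is an orthogonal summand of $L'^\vee$ with unimodular complement.
By Witt cancellation the two unimodular complements span isometric spaces, so they are isometric.
\end{proof}

\subsection{The decomposition}
Let $\rmO(L)$ be the stabilizer of $L$.
By Lemma~\ref{lift}, each $\sigma\in\cale(\rmO(W_L))$ is an irreducible representation of $\rmO(L)$.
For an irreducible smooth representation $\Pi$ of $\rmO(\bbW)$, let $\Theta(\Pi)$ be its big theta lift,
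that is, the space of $\rmO(\bbW)$-coinvariants of $\cals(\bbW^n)\otimes\Pi^\vee$.
We write $\ind$ for compact induction.

\begin{theorem}\label{padic}
\begin{enumerate}
\item[(i)] Let $W\in\calw$ and $\sigma\in\cale(\rmO(W))$, with $\eta_n(\sigma)\neq0$.
Then $\eta_n(\sigma)$ occurs in $\cals(\bbW^n)$ if and only if $W\simeq W_L$ for some integral lattice $L$.
In that case $\Hom_K(\eta_n(\sigma),\cals(\bbW^n))$ is a quotient of $\ind_{\rmO(L)}^{\rmO(\bbW)}\sigma$.
\item[(ii)] Suppose that $n\geq\dim\bbW$. Then
\[
\cals(\bbW^n)\simeq\bigoplus_{L,\sigma}\eta_n(\sigma)\otimes\ind_{\rmO(L)}^{\rmO(\bbW)}\sigma,
\]
where $L$ runs over the $\rmO(\bbW)$-orbits of integral lattices and $\sigma$ over $\cale(\rmO(W_L))$.
The $\eta_n(\sigma)$ in this sum are irreducible and pairwise non-isomorphic, and
\[
\Theta(\Pi)|_K\simeq\bigoplus_{L,\sigma}\dim\Hom_{\rmO(L)}(\sigma,\Pi)\cdot\eta_n(\sigma).
\]
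\end{enumerate}
\end{theorem}
\begin{proof}
By (\ref{span}), $\cals(\bbW^n)$ is the sum of the subspaces $\omega^\new_{n,W_L}$, which are permuted by $\rmO(\bbW)$.
By Theorem~\ref{duality}, the $\eta_n(\sigma)$-isotypic part of such a subspace
is $\eta_n(\sigma)\otimes\sigma$ if $W_L\simeq W$, and is zero otherwise.
The lattices with $W_L\simeq W$ form one orbit by Lemma~\ref{lift}.
This proves (i).

Each $W_L$ is generated by $\dim\bbW$ elements.
So in (ii) the sum is direct and all the $\eta_n(\sigma)$ are nonzero, by Corollary~\ref{stable}.
The last formula follows by Frobenius reciprocity.
\end{proof}

Howe \cite{Ho} and Waldspurger \cite{Wa} proved generation theorems of this kind,
by means of lattice models, for the vectors fixed by $K$ and by certain congruence subgroups.
Part (i) gives a single irreducible generating type for each individual $K$-type.

\end{document}
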